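\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\calclayout
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\pom}{\partial\Omega}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Harmonic measure without Ahlfors regularity]{Harmonic measure without Ahlfors regularity: Poisson kernels in $L^p$ and big pieces of chord-arc domains}
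\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a geometric characterization of quantitative absolute continuity of harmonic measure for an arbitrary open set $\Omega\subset\ree$, $n\ge2$. Nothing is assumed about the size or the thickness of $\pom$, or about the connectivity of $\Omega$. We show that the Poisson kernel exists and satisfies scale invariant $L^p$ bounds for all $p$ near $1$ if and only if $\Omega$ has interior big pieces of chord-arc domains. Both properties already follow from a lower bound for harmonic measure on a big piece of the boundary. This removes all background hypotheses from the characterization of Azzam, Hofmann, Martell, Mourgoglou and Tolsa, and extends to higher dimensions the Bishop--Jones description of the planar domains with $\log f'\in BMOA$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The point of departure for this paper is a theorem of Hofmann, Martell and Uriarte-Tuero \cite{HMU}, which is a scale invariant converse, in higher dimensions, to the theorem of F. and M. Riesz \cite{RR}. It says that if $\Omega\subset\ree$ is a uniform domain with Ahlfors--David regular (ADR) boundary, then $L^p$ bounds for the Poisson kernel force $\pom$ to be uniformly rectifiable. Such a domain is then chord-arc \cite{AHMNT}. The connectivity hypothesis was removed in \cite{HLMN} and \cite{MT}, and the program culminated in \cite{AHMMT}: for an open set with ADR boundary and interior corkscrew points, harmonic measure is weak-$A_\infty$ if and only if the set has interior big pieces of chord-arc domains. See also \cite{Az1}, the recent paper \cite{Ca}, and the survey \cite{To}. Ahlfors regularity is a standing hypothesis in this characterization, and the proofs rest on the dyadic cubes and the David--Semmes theory \cite{DS} that it supplies. Yet the geometric condition makes sense for every open set, and it does not even imply that the boundary has locally finite area.

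In the present paper we prove the characterization for all open sets (Theorem \ref{t:main}). The hypothesis on harmonic measure can be weakened considerably as well. It is enough that, for each pole, harmonic measure dominate a fixed multiple of normalized Hausdorff measure on some big piece of the nearby boundary. This is exactly the information that David and Jerison \cite{DJ} extract from a subdomain by the maximum principle, so our result says that their argument can always be reversed. The main step (Theorem \ref{t:pole}) concerns a single pole: if harmonic measure has $n$-dimensional density comparable to one at all scales on a set of definite mass, then a big piece of that set lies on the boundary of a chord-arc subdomain centered at the pole.

For simply connected planar domains, a theorem of this generality is due to Bishop and Jones \cite{BJ}. They showed that the Riemann map satisfies $\log f'\in BMOA$ precisely when every point lies in a chord-arc subdomain which shares a definite length with the boundary. In higher dimensions, it was pointed out in \cite{HMU} that the results there come close to a large constant version of the work of Kenig and Toro \cite{KT}, with $\log k\in BMO$ in place of $\log k\in VMO$. Condition (d) of Theorem \ref{t:main} is a $BMO$ condition of this kind, in which the constant subtracted from $\log k$ is the one dictated by scaling.

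The closest higher dimensional results that do not assume Ahlfors regularity seem to be the following. The qualitative theorem of \cite{seven} shows, in any domain, that harmonic measure is rectifiable where it is absolutely continuous on a set of finite area. In \cite{MT}, an $A_\infty$ type condition with respect to a measure of polynomial growth is shown to imply that the Riesz transform is bounded. For lower content regular boundaries, Azzam \cite{Az2} relates corona decompositions of harmonic measure to sums of $\beta$-numbers, and a two-phase problem for thick domains is treated in \cite{AMT}.

Our proof uses no singular integrals, no monotonicity formula and no results on uniform rectifiability. It takes several ideas from earlier work. The use of almost linearity of the Green function $u$, measured by $\int u|\nabla^2u|^2$, goes back to \cite{AC,LV,HLMN}. Lipschitz graphs built as envelopes of cones are from \cite{DJ}, and unions of fattened Whitney cubes are used as in \cite{HM,AHMMT}. The self-improvement in Section \ref{s:converse} is in the spirit of Bennewitz and Lewis \cite{BL}. The new ingredients are a family of disjoint Lipschitz subdomains whose graphs follow the boundary at every scale, and a Green potential which bounds the number of Lipschitz domains that Brownian motion must cross.

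\subsection{Notation and Definitions}

\begin{list}{$\bullet$}{\leftmargin=0.4cm \itemsep=0.15cm}

\item Throughout, $n\ge2$ and $\Omega$ is a non-empty open proper subset of $\ree$, not necessarily connected. For an open set $O$ we write $\delta_O(X)=\dist(X,\partial O)$, and we put $\delta=\delta_\Omega$. Balls $B(X,r)$ are open, and $H^n$ is $n$-dimensional Hausdorff measure.

\item The constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$ and on the constants in the hypotheses of the statement being proved.

\item We let $\xi_t$ be Brownian motion with generator $\Delta$, with law $\PP^X$ when started at $X$, and we let $\tau_O$ be its exit time from $O$. Harmonic measure is $\omega^X_O(E)=\PP^X(\tau_O<\infty,\ \xi_{\tau_O}\in E)$. The Green function $G_O(X,Y)$ is the density of the occupation measure up to time $\tau_O$. It is symmetric, vanishes off $O$, and is at most $C|X-Y|^{1-n}$. We drop the subscript when $O=\Omega$.

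\item We say that $\omega^X$ \emph{has a Poisson kernel} if $\omega^X(\pom)=1$ and there is a Borel function $k^X\ge0$ with $\omega^X(E)=\int_Ek^X\,dH^n$ for all Borel $E\subset\pom$. We do not assume that $H^n$ is $\sigma$-finite on $\pom$.

\item The covering theorems of Vitali and Besicovitch, and the density theorem for Hausdorff measure, may be found in \cite{Ma}.
\end{list}

\begin{definition}({\bf Chord-arc domains}).\label{d:cad}
A bounded open set $D$ is \emph{$K$-chord-arc} if the following hold.
\begin{enumerate}
\item[(i)] Any $Y,Y'\in D$ are joined by a curve $\gamma\subset D$ of length at most $K|Y-Y'|$ such that $\delta_D(W)\ge K^{-1}\min(\ell,\ell')$ for $W\in\gamma$. Here $\ell,\ell'$ are the lengths of the arcs of $\gamma$ from $W$ to $Y$ and to $Y'$.
\item[(ii)] For $x\in\partial D$ and $r>0$, the set $B(x,r)\setminus D$ contains a ball of radius $r/K$.
\item[(iii)] $K^{-1}r^n\le H^n(\partial D\cap B(x,r))\le Kr^n$ for $x\in\partial D$ and $0<r\le\diam D$.
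\end{enumerate}
These are the bounded NTA domains of \cite{JK} whose boundaries are ADR.
\end{definition}

\begin{definition}({\bf Big pieces}).\label{d:bp}
Given a Borel set $F\subset\pom$, let $\G(F,K)$ be the set of those $X\in\Omega$ for which there is a $K$-chord-arc domain $D$ with
\[
B\big(X,\delta(X)/K\big)\subset D\subset\Omega\cap B\big(X,K\delta(X)\big),\qquad H^n(\partial D\cap F)\ge\delta(X)^n/K .
\]
We say that $\Omega$ has \emph{interior big pieces of chord-arc domains} if $\G(\pom,K)=\Omega$ for some $K$.
\end{definition}

\begin{definition}({\bf Thickness}).\label{d:thick}
We say that $\Omega$ is \emph{$M$-thick} if
\[
\PP^Z\big(\tau_\Omega\le\tau_{B(Z,M\delta(Z))}\big)\ge1/M\qquad\text{for all }Z\in\Omega .
\]
This is a form of the capacity density condition; cf. \cite{An}.
\end{definition}

\subsection{Statement of the Main Results}

\begin{theorem}\label{t:main}
Let $\Omega\subsetneq\ree$, $n\ge2$, be any non-empty open set. The following are equivalent, and the constants in each condition depend only on $n$ and on those in any other.
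\begin{enumerate}
\item[(a)] There is $K$ such that for every $X\in\Omega$ there is a Borel set $F_X\subset\pom\cap B(X,K\delta(X))$ with $H^n(F_X)\ge\delta(X)^n/K$ and
\[
\omega^X(E)\ge\frac{H^n(E)}{K\,\delta(X)^n}\qquad\text{for all Borel }E\subset F_X .
\]
\item[(b)] $\Omega$ has interior big pieces of chord-arc domains.
\item[(c)] Every $\omega^X$ has a Poisson kernel, and there are $\eps\in(0,1)$ and $C$ such that
\[
\int_{\pom}(k^X)^p\,dH^n\le C\,\delta(X)^{n(1-p)}\qquad\text{for all }X\in\Omega\text{ and }|p-1|\le\eps .
\]
\item[(d)] Every $\omega^X$ has a Poisson kernel, and
\[
\sup_{X\in\Omega}\int_{\pom}\big|\log\big(\delta(X)^nk^X\big)\big|\,d\omega^X<\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Without an upper bound on the area of the boundary, exponents on both sides of $1$ are needed in (c). This is visible already in the plane. Let $f$ be a conformal map of the disc such that $f'$ is a singular inner function \cite{DSS}, and let $X=f(z)$. Then $\delta(X)k^X\lesssim|f'(z)|\le1$. Hence the bound in (c) holds for every $p>1$, while (d) fails because $\inf|f'|=0$.
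\end{remark}

The implication (a)$\Rightarrow$(b) is deduced from the following result.

\begin{theorem}\label{t:pole}
Let $\Omega$ be $M$-thick, let $X\in\Omega$, and put $r=\delta(X)$. Suppose that $F\subset\pom\cap B(X,Mr)$ is a Borel set with $\omega^X(F)\ge1/M$, and that
\begin{equation}\label{e:density}
M^{-1}(\rho/r)^n\le\omega^X\big(B(y,\rho)\big)\le M(\rho/r)^n\qquad\text{for all }y\in F,\ 0<\rho\le r .
\end{equation}
Then $X\in\G(F,K)$, where $K$ depends only on $n$ and $M$.
\end{theorem}

We record two consequences of Theorem \ref{t:main}. The first is immediate, since condition (b) is purely metric.

\begin{corollary}
Conditions (a), (c) and (d) are preserved by bi-Lipschitz homeomorphisms of $\ree$.
\end{corollary}

\begin{corollary}\label{c:adr}
Write $\Delta_X=\pom\cap B(X,K\delta(X))$. Suppose that there are $K$, $C$ and $p>1$ such that, for every $X\in\Omega$, the restriction of $\omega^X$ to $\Delta_X$ has a density $k^X$ with respect to $H^n$, and
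\[
H^n(\Delta_X)\le C\delta(X)^n,\qquad\omega^X(\Delta_X)\ge1/C,\qquad\int_{\Delta_X}(k^X)^p\,dH^n\le C\delta(X)^{n(1-p)} .
\]
Then (a)--(d) hold.
\end{corollary}

Indeed, the set $F_X=\{y\in\Delta_X:k^X(y)\ge(2C^2\delta(X)^n)^{-1}\}$ has harmonic measure at least $1/(2C)$. By H\"older's inequality, $H^n(F_X)\gtrsim\delta(X)^n$, which is (a).

Suppose that $\pom$ is ADR, and that $\Omega$ is bounded or $\pom$ is unbounded. Then the first two bounds in Corollary \ref{c:adr} hold for large $K$, the second by Bourgain's lemma \cite{Bo}, and the third follows from the weak-$A_\infty$ property. If $\Omega$ also has interior corkscrew points, then (b) implies that $\pom$ is uniformly rectifiable \cite{DJ,DS}. Thus in this setting we recover the main theorem of \cite{HMU}, the harmonic case of \cite{HLMN}, and the necessity part of \cite{AHMMT}. None of these is used below.

\section{Proof of Theorem \ref{t:pole}}

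\subsection{Preliminaries}

The following estimates are standard. We include the short proofs.

\begin{lemma}\label{l:basic}
Let $\Omega$ be $M$-thick, let $X\in\Omega$, and put $u=G(X,\cdot)$ and $\mu=\omega^X$. There are $\alpha>0$ and $C_1$, depending only on $n$ and $M$, such that
\begin{equation}\label{e:decay}
\PP^Z\big(\tau_{B(Z,A\delta(Z))}<\tau_\Omega\big)\lesssim A^{-\alpha}\qquad\text{for }Z\in\Omega,\ A\ge1 .
\end{equation}
If $x\in\pom$ and $X\notin B(x,2r)$, then
\begin{align}
\mu(B(x,r))&\lesssim r^{n-1}\sup_{B(x,2r)}u,\label{e:mu-u}\\
\sup_{B(x,r)}u&\lesssim r^{1-n}\mu(B(x,C_1r)),\label{e:u-mu}\\
u(Z)&\lesssim(\delta(Z)/r)^\alpha\sup_{B(x,2r)}u\qquad\text{for }Z\in\Omega\cap B(x,r).\label{e:holder}
\end{align}
Finally, if $Z\in\Omega$ and $X\notin B(Z,\delta(Z)/2)$, then, as measures,
\begin{equation}\label{e:pole}
\delta(Z)^{n-1}u(Z)\,\omega^Z\lesssim\mu .
\end{equation}
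\end{lemma}

\begin{proof}
If $R\ge\delta(Z)$, then $\delta\le2R$ on $\partial B(Z,R)$. So from any point of $\Omega$ on this sphere, the path exits $\Omega$ before it leaves $B(Z,(2M+2)R)$ with probability at least $1/M$. Iteration gives \eqref{e:decay}. For \eqref{e:mu-u}, apply Dynkin's formula $\int\phi\,d\mu=\int u\,\Delta\phi$ to a smooth cut-off $\phi$ supported in $B(x,2r)$ and equal to $1$ on $B(x,r)$.

For \eqref{e:u-mu}, let $T$ be the hitting time of $\overline{B(x,2r)}$. If $Y\in B(x,r)$, then
\[
u(Y)=\EE^X[G(\xi_T,Y);\,T<\tau_\Omega]\lesssim r^{1-n}\,\PP^X(T<\tau_\Omega),
\]
and by thickness the last probability is at most $M\mu(B(x,(2M+3)r))$. For \eqref{e:holder}, start the path at $Z$, stop it on leaving $B(Z,r)$, and use the symmetry of $G$ and \eqref{e:decay}. Lastly, the argument for \eqref{e:u-mu} shows that the path from $X$ reaches $\overline{B(Z,\delta(Z)/4)}$ before time $\tau_\Omega$ with probability $\gtrsim\delta(Z)^{n-1}u(Z)$. The strong Markov property and Harnack's inequality then give \eqref{e:pole}.
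\end{proof}

In the next lemma, \eqref{e:ainfty} is the theorem of David--Jerison \cite{DJ} and Semmes \cite{Se}. The other two estimates are the comparison of harmonic measure with the Green function and the non-tangential maximal estimate of \cite{JK}, the latter combined with Green's identity.

\begin{lemma}\label{l:cad}
Let $D$ be $K$-chord-arc with diameter $r$, let $Z\in D$ satisfy $\delta_D(Z)\ge r/K$, and put $\nu=\omega_D^Z$. There is $\theta=\theta(n,K)\in(0,1)$ such that
\begin{equation}\label{e:ainfty}
\big(H^n(E)/r^n\big)^{1/\theta}\lesssim\nu(E)\lesssim\big(H^n(E)/r^n\big)^{\theta}\qquad\text{for Borel }E\subset\partial D .
\end{equation}
For $A\ge2$ and $x\in\partial D$, set $\Upsilon_A(x)=\{Y\in D:|Y-x|<A\delta_D(Y)\}$. Then, with constants that depend also on $A$,
\begin{equation}\label{e:cfms}
\nu\big(B(x,A\delta_D(Y))\big)\lesssim\delta_D(Y)^{n-1}G_D(Z,Y)\qquad\text{for }Y\in\Upsilon_A(x),
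\end{equation}
and every bounded harmonic function $g$ in $D$ satisfies
\begin{equation}\label{e:NS}
\int_{\partial D}\sup_{\Upsilon_A(x)}|g-g(Z)|^2\,d\nu(x)\lesssim\int_DG_D(Z,Y)\,|\nabla g(Y)|^2\,dY .
\end{equation}
\end{lemma}

A bounded open set which is star-shaped with respect to every point of a ball, of radius comparable to its diameter, is the image of a ball under a radial bi-Lipschitz map. It is therefore chord-arc with controlled constants. A \emph{$K$-star at $Z\in\Omega$} is an open set $D$ with
\[
B(Z,\delta(Z)/K)\subset D\subset\Omega\cap B(Z,K\delta(Z))
\]
which is star-shaped with respect to every point of $B(Z,\delta(Z)/K)$.

\subsection{Step 1: Passing to a subdomain with a Lipschitz Green function}

We show that it suffices to prove Theorem \ref{t:pole} under the following hypotheses, in which $u=G(X,\cdot)$, $\mu=\omega^X$, and $\Lambda$ is a constant:
\begin{equation}\label{e:standing}
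\begin{gathered}
\delta(X)=1,\quad\Omega\text{ is $\Lambda$-thick},\quad u\le\Lambda\delta\ \text{ and }\ |\nabla u|\le\Lambda\ \text{ in }\Omega\setminus B(X,1/2),\\
F\subset\pom\cap B(X,\Lambda)\text{ is compact},\quad\mu(F)\ge1/\Lambda,\\
\mu(B(y,\rho))\ge\rho^n/\Lambda\quad\text{for }y\in F,\ 0<\rho\le1 .
\end{gathered}
\end{equation}

Let $\Omega$, $X$ and $F$ be as in the theorem. By scaling and inner regularity, we may suppose that $\delta(X)=1$ and that $F$ is compact with $\mu(F)\ge1/(2M)$. Put $d(Y)=\dist(Y,F)$. For small $\kappa>0$ consider the open set
\[
U=\Omega\setminus\bigcup_{x\in\pom}\{Y:|Y-x|\le\kappa\,d(x)\}.
\]
If $Y\in\Omega\setminus U$, then $\delta(Y)\le2\kappa d(Y)$, so that $\omega^Y(F)\lesssim\kappa^\alpha$ by \eqref{e:decay}. We can therefore fix $\kappa=\kappa(n,M)$ so that $\omega_U^X(F)\ge1/(4M)$ and $B(X,3/4)\subset U$.

If $Y\in U$, then $d(Y)\le2\delta(Y)/\kappa$. It follows that
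\begin{equation}\label{e:ulin}
u\lesssim\delta\qquad\text{in }U\setminus B(X,1/4).
\end{equation}
Indeed, when $d(Y)\le1/4$ we use \eqref{e:u-mu} at a nearest point of $F$, together with the upper bound in \eqref{e:density}. Otherwise $\delta(Y)\gtrsim1$ and $u(Y)\lesssim1$.

We claim that $U$ is thick, and that $v=G_U(X,\cdot)$ satisfies $v\lesssim\delta_U$ in $U\setminus B(X,1/4)$. At points $Y$ with $\delta(Y)\le100\,\delta_U(Y)$, both assertions are inherited from $\Omega$, since $\tau_U\le\tau_\Omega$ and $v\le u$. At any other point $Y$, a nearest point $z\in\partial U$ lies in one of the removed balls, whose radius is at least $\delta(z)\ge\delta(Y)/2$. So $z$ lies in a closed ball $B_0\subset\ree\setminus U$ of radius $\delta(Y)/100>\delta_U(Y)$. This gives thickness at $Y$. If $Y\notin B(X,1/4)$, then $X\notin B(Y,\delta(Y)/10)$, so $v\le u\lesssim\delta(Y)$ on $3B_0$ by \eqref{e:ulin} and Harnack's inequality. The path from $Y$ leaves $3B_0$ before it hits $B_0$ with probability $\lesssim\delta_U(Y)/\delta(Y)$. Hence $v(Y)\lesssim\delta_U(Y)$, as claimed.

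Next, by the Besicovitch covering theorem, the points $y$ such that $\omega_U^X(F\cap B(y,\rho))<\eps_1\mu(B(y,\rho))$ for some $\rho\le1$ form a set whose intersection with $F$ has $\omega_U^X$ measure at most $C\eps_1$. Taking $\eps_1$ small, we obtain a compact set $F_1\subset F\cap\partial U$ such that $\omega_U^X(F_1)\gtrsim1$, and $\omega_U^X(B(y,\rho))\gtrsim\rho^n$ for $y\in F_1$ and $\rho\le1$.

Now dilate by the factor $1/\delta_U(X)\in[1,4/3]$. Then $U$ and $F_1$ satisfy \eqref{e:standing} with $\Lambda=\Lambda(n,M)$, the gradient bound following from interior estimates. The conclusion of the theorem for $(U,F_1)$ implies the conclusion for $(\Omega,F)$.

In Steps 2 and 3 we assume \eqref{e:standing}, and constants depend on $n$ and $\Lambda$. We note two consequences. First, by \eqref{e:mu-u},
\begin{equation}\label{e:growth}
\mu(B(Y,\rho))\lesssim\rho^n\qquad\text{for all balls }B(Y,\rho).
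\end{equation}
Second,
\begin{equation}\label{e:square}
\int_{\Omega\setminus B(X,3/4)}u\,|\nabla^2u|^2\lesssim1 .
\end{equation}
To see this, let $f=\chi|\nabla u|^2$, where $\chi$ is a smooth cut-off which vanishes on $B(X,3/5)$ and equals $1$ off $B(X,3/4)$. Then $0\le f\le\Lambda^2$. Also $|\Delta f|\lesssim1$ in $B(X,3/4)$, and $\Delta f=2|\nabla^2u|^2$ elsewhere. For open sets $O$ with $B(X,3/4)\subset O\Subset\Omega$, Dynkin's formula gives $\int G_O(X,\cdot)\Delta f\le\Lambda^2$. Letting $O$ increase to $\Omega$ proves \eqref{e:square}.

\subsection{Step 2: Lipschitz graphs that follow $F$ at all scales}

\begin{lemma}\label{l:graphs}
There are constants $L\ge8$ and $\rho_0>0$, and a countable family of $L$-Lipschitz graphs $\Gamma_i$ over hyperplanes, with points $z_i\in\Gamma_i\cap\pom$ and radii $r_i>0$, such that
\begin{equation}\label{e:packing}
\sum_ir_i^n\lesssim1,
\end{equation}
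and such that for every $y\in F$ and $0<\rho\le\rho_0$ there is an index $i$ with
\begin{equation}\label{e:follow}
\rho\lesssim r_i,\qquad|y-z_i|\lesssim r_i,\qquad\dist(y,\Gamma_i)\lesssim\rho .
\end{equation}
\end{lemma}

\begin{proof}
Fix $y\in F$ and $\rho\le\rho_0$. We first construct a Lipschitz domain $D=D(y,\rho)\subset\Omega\cap B(y,C\rho)$. We take $\rho_0$ to be a power of $2$, so small that $B(y,C\rho_0)$ misses $B(X,3/4)$.

By \eqref{e:standing} and \eqref{e:mu-u}, there is $Z_0\in B(y,2\rho)$ with $u(Z_0)\gtrsim\rho$. Then $r_0:=\delta(Z_0)\approx\rho$, and $u(Z_0)\ge\lambda r_0$ for a constant $\lambda\in(0,1)$. Choose coordinates $(x',x_{n+1})$ in which a point of $\pom$ nearest to $Z_0$ is the origin and $Z_0=r_0e$, where $e=e_{n+1}$. Since $u(se)\le\Lambda s$, the mean value theorem provides $r\in[\lambda r_0/(2\Lambda),r_0]$ such that
\[
Z:=re\quad\text{and}\quad p:=\nabla u(Z)\quad\text{satisfy}\quad p\cdot e\ge\lambda/2 .
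\]
We have $\delta(Z)=r\approx\rho$. Moreover $u(Z)\gtrsim r|p|\gtrsim r$, because $u$ is positive and harmonic in $B(Z,r)$.

Put $L=8\Lambda/\lambda$, and define the $L$-Lipschitz function
\[
\varphi(x')=\max\big\{w_{n+1}-L|x'-w'|:\ w\in\pom,\ |w'|\le r/2,\ w_{n+1}\le r\big\}.
\]
As $B(Z,r)\subset\Omega$, each such $w$ satisfies $w_{n+1}\le|w'|^2/r\le|w'|/2$. Hence $\varphi(0)=0$ and $\varphi\le r/4$. For the same reason,
\begin{equation}\label{e:below}
w_{n+1}\le\varphi(w')\qquad\text{whenever }w\in\pom,\ |w'|\le r/2,\ w_{n+1}<8r/5 .
\end{equation}
So the Lipschitz domain
\[
D=\{|x'|<r/4,\ \varphi(x')<x_{n+1}<3r/2\}
\]
satisfies $B(Z,r/4)\subset D\subset\Omega$. We claim that
\begin{equation}\label{e:pay}
r^n\lesssim\mu(\partial D\cap\pom)+\int_Du\,|\nabla^2u|^2 .
\end{equation}

Let $x=(x',\varphi(x'))$ with $|x'|\le r/20$, and suppose that $x\notin\pom$. Let $w$ attain the maximum in the definition of $\varphi(x')$, and put $h=|x'-w'|>0$. From $|w'|/2-Lh\ge\varphi(x')\ge-L|x'|$ we obtain $|w'|\le3|x'|$, and so $h\le r/5$. On the segment $[w',x']$ we have $\varphi=w_{n+1}-L|\cdot-w'|$. Thus the segment from $P_1=w+he$ to $P_2=x+he$ lies in $D$, at distance at least $h/(L+1)$ from $\partial D$. In particular it lies in $\Upsilon_A(x)$, with $A=(L+2)^2$. Now
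\[
u(P_2)-u(P_1)\ge-u(P_1)\ge-\Lambda h,\qquad p\cdot(P_2-P_1)\le\Lambda h-\tfrac12\lambda Lh=-3\Lambda h .
\]
Consequently $|\nabla u-p|\ge2\Lambda/(L+1)$ at some point of $\Upsilon_A(x)$.

By \eqref{e:ainfty}, the part of the graph over $\{|x'|\le r/20\}$ has $\omega_D^Z$ measure $\gtrsim1$. Applying \eqref{e:NS} to the components of $\nabla u$, we deduce that
\[
1\lesssim\omega_D^Z(\pom)+\int_DG_D(Z,\cdot)\,|\nabla^2u|^2 .
\]
The first term is at most $\omega^Z(\partial D\cap\pom)$, which is $\lesssim r^{-n}\mu(\partial D\cap\pom)$ by \eqref{e:pole}. For the second term, note that $u\gtrsim r$ on $B(Z,r/4)$. The maximum principle then gives $G_D(Z,\cdot)\lesssim r^{-n}u$ off $B(Z,r/8)$. The integral over $B(Z,r/8)$ is
\[
\lesssim r^2\sup_{B(Z,r/8)}|\nabla^2u|^2\lesssim r^{-n}\int_{B(Z,r/4)}u\,|\nabla^2u|^2 .
\]
This proves \eqref{e:pay}.

We now select a pairwise disjoint family. For $\rho=\rho_0,\rho_0/2,\rho_0/4,\dots$ in turn, choose a maximal collection of domains $D(y,\rho)$, $y\in F$, which are disjoint from one another and from all those chosen earlier. Each of these collections is finite. Let $D_i$ be the chosen domains, and let $r_i$, $\Gamma_i$ and $z_i$ be the corresponding radius $r$, graph of $\varphi$, and origin. The $D_i$ are disjoint and satisfy a uniform interior cone condition, so a point can lie on only boundedly many of their boundaries. Therefore \eqref{e:packing} follows from \eqref{e:pay} and \eqref{e:square}.

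It is enough to prove \eqref{e:follow} when $\rho$ is a power of $2$. By maximality, $D(y,\rho)$ meets some $D_i$ with $r_i\gtrsim\rho$. So there is $Y\in D_i$ with $|Y-y|\lesssim\rho$, and $|y-z_i|\lesssim r_i$. If $|Y-y|\ge r_i/10$, then $\dist(y,\Gamma_i)\le|y-z_i|\lesssim\rho$. Otherwise \eqref{e:below} shows that $y$ is on or below $\Gamma_i$. As $Y$ is above $\Gamma_i$, we get $\dist(y,\Gamma_i)\le|Y-y|\lesssim\rho$.
\end{proof}

\subsection{Step 3: A potential that counts stars}

Set
\[
\Omega^*=\{Z\in\Omega:\omega^Z(F)\ge1/(2\Lambda)\}.
\]
If $Z\in\Omega^*$, then $\dist(Z,F)\lesssim\delta(Z)$ by \eqref{e:decay}. Also $|Z-X|\le R$ for a constant $R$, because the path from $Z$ hits $B(X,\Lambda)$ with probability at most $(\Lambda/|Z-X|)^{n-1}$.

\begin{lemma}\label{l:stars}
There are constants $K_0$ and $c_0>0$, and a Borel function $q\ge0$ on $\Omega$ with $\int u\,q\lesssim1$, such that every $Z\in\Omega^*$ has a $K_0$-star $D$ for which
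\begin{equation}\label{e:step}
\omega_D^Z(\pom)+\int_DG_D(Z,Y)\,q(Y)\,dY\ge c_0 .
\end{equation}
\end{lemma}

\begin{proof}
We use a large constant $C_2$, and small constants $\rho_1\le\rho_0$ and $\eps$, which are fixed below. Write $t_i(Y)=\dist(Y,\Gamma_i)$ and $B_i=B(z_i,C_2r_i)$, and define
\begin{align*}
S_0&=\{Y\in\Omega\cap B(X,2R+1):\delta(Y)\ge\rho_1/2\},\\
S_i'&=\{Y\in\Omega\cap B_i:\delta(Y)<1/4,\ t_i(Y)\le\delta(Y)/2\},\\
S_i''&=\{Y\in\Omega\cap B_i:\delta(Y)<1/4,\ \eps^2t_i(Y)\le\delta(Y)\le\eps\,t_i(Y)\}.
\end{align*}
Roughly, $S_i'$ marks the places where $\Gamma_i$ passes through $\Omega$, and $S_i''$ marks the places where $\pom$ leaves $\Gamma_i$. Let $S$ be the union of all these sets, and put $q=\delta^{-2}1_S$.

Clearly $\int_{S_0}u\,\delta^{-2}\lesssim1$. For $Y\in S_i'$ we have
\[
u(Y)\delta(Y)^{-2}\lesssim\delta(Y)^{-1}\lesssim\delta(Y)^{-n-1}H^n\big(\Gamma_i\cap B(Y,3\delta(Y)/4)\big).
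\]
If $x\in B(Y,3\delta(Y)/4)$, then $\delta(Y)\approx\delta(x)$. So Fubini's theorem gives $\int_{S_i'}u\,\delta^{-2}\lesssim H^n(\Gamma_i\cap CB_i)\lesssim r_i^n$. For $Y\in S_i''$, \eqref{e:u-mu} gives
\[
u(Y)\delta(Y)^{-2}\lesssim\delta(Y)^{-n-1}\mu\big(B(Y,C_3\delta(Y))\big),\qquad C_3=2C_1+1 .
\]
We require that $C_3\eps\le1/2$. Then $x\in B(Y,C_3\delta(Y))$ implies $\delta(Y)\approx t_i(x)$, with constants depending on $\eps$. By Fubini's theorem and \eqref{e:growth}, $\int_{S_i''}u\,\delta^{-2}\lesssim\mu(CB_i)\lesssim r_i^n$. In view of \eqref{e:packing}, we conclude that $\int u\,q\lesssim1$.

Now let $Z\in\Omega^*$ and $r=\delta(Z)$. If $r>\rho_1$, then $D=B(Z,r/2)$ lies in $S_0$, and \eqref{e:step} is clear. Suppose that $r\le\rho_1$. Applying \eqref{e:follow} with $\rho=r$ at a point of $F$ nearest to $Z$, we find $i$ with
\[
r\lesssim r_i,\qquad|Z-z_i|\lesssim r_i,\qquad t_i(Z)\lesssim r .
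\]
The domains constructed below lie in $B(Z,Cr)$. We fix $C_2$ and $\rho_1$ so that this ball lies in $B_i\cap\{\delta<1/4\}$. If $t_i(Z)\le r/4$, then $D=B(Z,r/20)$ lies in $S_i'$, and again \eqref{e:step} is clear.

There remains the case $t_i(Z)>r/4$. Choose coordinates in which $Z=0$ and $\Gamma_i$ is the graph of an $L$-Lipschitz function $\psi$ with $\psi(0)<0$, and let $e=e_{n+1}$. Put $a=1/(50L)$. Then $-Cr\le\psi(x')\le-r/5$ for $|x'|\le ar$. Define
\[
\varphi(x')=\max\Big(\psi(x'),\ \sup\big\{w_{n+1}-2L|x'-w'|:\ w\in\pom,\ |w'|\le ar,\ w_{n+1}\le0\big\}\Big),
\]
and
\[
D=\{|x'|<ar,\ \varphi(x')<x_{n+1}<r/2\}.
\]
The points $w$ above satisfy $w_{n+1}\le-r/2$. So $\varphi$ is $2L$-Lipschitz, $\varphi\le-r/5$ for $|x'|\le ar$, and $B(Z,ar)\subset D\subset\Omega$. Moreover $D$ is star-shaped with respect to $B(Z,ar)$. Indeed, a segment from $W\in D$ to this ball stays above the level $-r/10$ if $W$ is above that level, and otherwise it rises with slope at least $2L$.

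Let $E$ be the set of points $x=(x',\varphi(x'))$ with $|x'|\le ar/2$. By \eqref{e:ainfty}, $\omega_D^Z(E)\gtrsim1$. We claim that for a constant $A$, and for every $x\in E\setminus\pom$, there is $P_x\in\Upsilon_A(x)$ such that, with $\rho_x=\delta_D(P_x)$,
\begin{equation}\label{e:station}
B_x:=B(P_x,\rho_x/2)\subset S\qquad\text{and}\qquad\delta\approx\rho_x\ \text{ on }B_x .
\end{equation}

Suppose first that $\varphi(x')=\psi(x')$. Then $x\in\Gamma_i\cap\Omega$ and $\delta(x)\lesssim r$. For small $c$, the point $P_x=x+c\,\delta(x)e$ satisfies $\rho_x\approx\delta(x)$ and $B_x\subset B(x,\delta(x)/4)\cap D\subset S_i'$.

Suppose next that $\varphi(x')>\psi(x')$. Let $w$ attain the supremum, and put $h=w_{n+1}-\psi(w')$. Since $w_{n+1}-2L|x'-w'|>\psi(w')-L|x'-w'|$, we have $L|x'-w'|<h\lesssim r$. In particular $|x-w|\le3h$. On $[w',x']$ we have $\varphi=w_{n+1}-2L|\cdot-w'|$, so the segment $[w,x]$ lies on the graph of $\varphi$. For small $s>0$, put
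\[
P_x=w+s(x-w)+she .
\]
This point is at height $sh$ above the graph, and at distance at least $sar/2\gtrsim sh$ from the lateral side of $D$. It is within $4sh$ of $w\in\pom$. Hence $\rho_x\approx sh$ and $\delta\approx sh$ on $B_x$. Since $t_i(w)\approx h$, we also have $t_i\approx h$ on $B_x$. These constants do not depend on $s$. We take $s=c\eps$ with $c$ small, and then fix $\eps$ small, to obtain $B_x\subset S_i''$. Finally $|P_x-x|\lesssim h\approx\rho_x/s$. This proves the claim.

By Vitali's lemma, we may choose disjoint balls $B(x_j,2A\rho_{x_j})$, with $x_j\in E\setminus\pom$, whose five-fold dilates cover $E\setminus\pom$. The balls $B_{x_j}$ are then disjoint. By \eqref{e:cfms}, with aperture $20A$, and \eqref{e:station},
\[
\omega_D^Z(E\setminus\pom)\le\sum_j\omega_D^Z\big(B(x_j,10A\rho_{x_j})\big)\lesssim\sum_j\int_{B_{x_j}}G_D(Z,\cdot)\,\delta^{-2}\le\int_DG_D(Z,\cdot)\,q .
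\]
As $\omega_D^Z(E)\gtrsim1$, this gives \eqref{e:step}.
\end{proof}

We can now finish the proof of Theorem \ref{t:pole}, given the following geometric lemma. It is valid for any open set $\Omega$ and any Borel set $F\subset\pom$, and is proved in Step 4.

\begin{lemma}\label{l:glue}
Let $D_0$ be a $K$-star at $Z\in\Omega$. Suppose that some Borel set $E\subset\partial D_0\cap(F\cup\G(F,K))$ satisfies $\omega_{D_0}^Z(E)\ge1/K$. Then $Z\in\G(F,K')$, where $K'$ depends only on $n$ and $K$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:pole}]
Let $\Phi(Y)=\int G(Y,\cdot)\,q$. Then $\Phi(X)\lesssim1$, and so $\eta:=\big(4\Lambda(1+\Phi(X))\big)^{-1}\gtrsim1$. Define a Borel function $g\le2$ on $\overline\Omega$ by
\[
g(Y)=\omega^Y(F)-\eta\,\Phi(Y)\quad\text{in }\Omega,\qquad g=1_F+\eta\quad\text{on }\pom .
\]
Then $g(X)\ge1/(2\Lambda)$, and $\{g\ge1/(2\Lambda)\}\subset F\cup\Omega^*$.

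Suppose that $Z\in\Omega$ and $g(Z)\ge1/(2\Lambda)$. Let $D$ be the star given by Lemma \ref{l:stars}. By the strong Markov property and \eqref{e:step},
\[
\int g\,d\omega_D^Z=g(Z)+\eta\Big(\omega_D^Z(\pom)+\int_DG_D(Z,\cdot)\,q\Big)\ge g(Z)+c_0\eta .
\]
Since $g\le2$ and $g(Z)\ge0$, it follows that
\begin{equation}\label{e:gain}
\omega_D^Z\big(\{g\ge g(Z)+c_0\eta/2\}\big)\ge c_0\eta/4 .
\end{equation}
Let $A_j=\{Y\in\Omega:g(Y)\ge1/(2\Lambda)+jc_0\eta/2\}$ for $j\ge0$. As $g\le1$ in $\Omega$, the set $A_J$ is empty for some $J\lesssim1$. If $Z\in A_j$, then the set in \eqref{e:gain} is contained in $F\cup A_{j+1}$. By Lemma \ref{l:glue} and downward induction on $j$, we obtain $A_j\subset\G(F,K_j)$, where $K_j$ depends only on $n$ and $\Lambda$. Since $X\in A_0$, the theorem follows.
\end{proof}

\subsection{Step 4: Proof of Lemma \ref{l:glue}}

In this step constants depend only on $n$ and $K$. By \eqref{e:ainfty}, $H^n(E)\gtrsim\delta(Z)^n$. If half of this measure lies in $F$, then $D_0$ itself is the required domain. So assume that $H^n(E\setminus F)\gtrsim\delta(Z)^n$.

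\smallskip\noindent{\bf The pieces.}
Fix $c_1\in(0,1)$ such that, whenever $Q$ is a $2K$-star and $x\notin Q$, each ball $B(x,\rho)$ contains a ball of radius $c_1\rho$ that misses $Q$. Put $N=10K/c_1$. By Vitali's lemma and the regularity of $\partial D_0$, there are finitely many points $W_1,\dots,W_m\in E\setminus F$, with $r_i=\delta(W_i)\lesssim\delta(Z)$, such that
\begin{equation}\label{e:sep}
\text{the balls }B(W_i,Nr_i)\text{ are disjoint},\qquad\sum_ir_i^n\gtrsim\delta(Z)^n .
\end{equation}
For $i\ge1$, let $P_i\subset B(W_i,Kr_i)$ be a chord-arc domain which shows that $W_i\in\G(F,K)$.

Let $V_i$ be the interior of the convex hull of $W_i$ and $B(Z,\delta(Z)/(2K))$, and put $P_0=\bigcup_iV_i$. This is a $2K$-star at $Z$. The cone with vertex $W_i$ over the twice larger ball lies in $D_0$, so $\delta(Y)\gtrsim|Y-W_i|$ on $V_i$. Since also $\delta(Y)\ge r_i-|Y-W_i|$, we have $\delta(Y)\gtrsim|Y-W_i|+r_i$ on $V_i$. Together with \eqref{e:sep}, this gives
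\begin{equation}\label{e:away}
\delta\gtrsim r_i\qquad\text{on }P_0\cap B(W_i,Nr_i/2).
\end{equation}
The union $P=P_0\cup P_1\cup\dots\cup P_m$ has the following three properties.

\smallskip
(P1) \emph{For $x\in\pom$ and $\rho>0$, the set $B(x,\rho)\setminus P$ contains a ball of radius $\gtrsim\rho$.}

Let $B'\subset B(x,\rho)$ be a ball of radius $c_1\rho$ that misses $P_0$. Suppose that $Kr_i\le c_1\rho/2$ for every $i\ge1$ such that $P_i$ meets $B(x,\rho)$. These $P_i$ then lie within $c_1\rho/2$ of $\overline{P_0}$, so $\frac12B'$ misses $P$. In the opposite case, $B(x,\rho)\subset B(W_i,Nr_i/2)$ for some $i$ with $r_i\gtrsim\rho$. Then $B(x,\rho)$ misses $P_j$ for $j\ne0,i$, and $B(x,c\rho)$ misses $P_0$ by \eqref{e:away}. As $x\notin P_i$, the latter ball contains a ball of radius $\gtrsim\rho$ that misses $P_i$.

\smallskip
(P2) \emph{For every ball $B$ of radius $\rho$, we have $\sum_{i\ge0}H^n(\partial P_i\cap B)\lesssim\rho^n$.}

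Each term is $\lesssim\rho^n$. By \eqref{e:sep}, at most one index $i\ge1$ with $r_i\ge\rho$ contributes. For the remaining contributing indices $i\ge1$, we have $H^n(\partial P_i)\lesssim r_i^n\lesssim H^n(\partial D_0\cap B(W_i,r_i))$, and these balls are disjoint subsets of $CB$.

\smallskip
(P3) \emph{Any $Y,Y'\in P$ are joined by a curve $\gamma\subset P$ of length $\lesssim|Y-Y'|+\delta(Y)+\delta(Y')$ such that, in the notation of Definition \ref{d:cad},}
\begin{equation}\label{e:cigar}
\delta(W)\gtrsim\min\big(\delta(Y)+\ell,\ \delta(Y')+\ell'\big)\qquad\text{for }W\in\gamma .
\end{equation}

If $Y$ and $Y'$ lie in the same piece, we take the curve from Definition \ref{d:cad}(i). It satisfies \eqref{e:cigar} because $\delta\ge\delta_{P_i}$ on $P_i$ and $\delta$ is $1$-Lipschitz. Otherwise, fix points $W_i'\in P_0\cap B(W_i,r_i/(2K))\subset P_i$, so that $\delta(W_i')\approx r_i$. If $Y\in P_i$ and $Y'\in P_j$ with $i,j\ge1$, we go from $Y$ to $W_i'$ in $P_i$, then to $W_j'$ in $P_0$, and then to $Y'$ in $P_j$. If $Y'\in P_0$, we go from $W_i'$ directly to $Y'$ in $P_0$. The arc in $P_i$ has length $\lesssim r_i\approx\delta(W_i')$, and $\delta(Y)\lesssim r_i$. The same holds in $P_j$. So \eqref{e:cigar} passes from the arcs to the whole curve. The length bound follows from $r_i+r_j\lesssim|Y-Y'|$ in the first case, by \eqref{e:sep}, and from $r_i\lesssim|Y-Y'|+\delta(Y')$ in the second, by \eqref{e:away}.

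\smallskip\noindent{\bf Regularization.}
The pieces may cross at bad angles, so we enlarge $P$ slightly. For small $\eps>0$, consider the maximal closed dyadic cubes $I\subset\Omega$ with $\diam I\le\eps\dist(I,\pom)$. They cover $\Omega$, and $\diam I\approx\eps\delta$ on $I$. Touching cubes have side lengths within a factor $4$ of each other. Let $I^*$ be the interior of $\frac{101}{100}I$. If $I$ and $J$ do not touch, then $\dist(I^*,J^*)\gtrsim\diam I+\diam J$. Define
\[
D=\bigcup_{I\cap P\ne\emptyset}I^* .
\]
Then $P\subset D\subset\Omega\cap B(Z,C\delta(Z))$. Each $Y\in D$ is within $C\eps\delta(Y)$ of $P$, and $\delta_D\gtrsim\eps\delta$ on $P$. The sets $\partial P_i\cap F$, $i\ge1$, are disjoint subsets of $\partial D$. So $H^n(\partial D\cap F)\gtrsim\delta(Z)^n$ by \eqref{e:sep}. It remains to check that $D$ is chord-arc.

There is a dimensional constant $c_2$ such that, for $Y\in\Omega$, the sets $I^*$ which meet $B(Y,c_2\eps\delta(Y))$ come from cubes that touch pairwise. Such cubes have a common point, so the corresponding $I^*$ contain a common ball of radius $\approx\eps\delta(Y)$. Thus, inside $B(Y,c_2\eps\delta(Y))$, the set $D$ is empty or coincides with a uniformly chord-arc subset of $D$. This gives (ii) and the upper bound in (iii) of Definition \ref{d:cad} for balls $B(x,\rho)$ with $\rho\le c_2\eps\delta(x)$. It also gives (i) when $|Y-Y'|<c_2\eps\delta(Y)$.

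Let $x\in\partial D$ and $\rho>c_2\eps\delta(x)$. If $\rho\le2\delta(x)$, then (ii) follows from the previous case, with a constant depending on $\eps$. If $\rho>2\delta(x)$, then (P1) gives a ball of radius $c\rho$ in $B(x,\rho)\setminus P$, with $c$ independent of $\eps$. We now fix $\eps$ so small that the concentric ball of half the radius misses $D$. This proves (ii).

For the upper bound in (iii), note that $\partial D\cap\pom\subset\bigcup_i\partial P_i$. The rest of $\partial D$ is covered by the sets $\partial I^*$, where $I$ meets some $P_i$ and touches a cube $J$ that misses $P$. For such $I$, the set $I\cup J$ meets $\partial P_i$, and $\diam I\lesssim\diam P_i$. Hence
\[
H^n(\partial I^*)\lesssim H^n(\partial P_i\cap20I).
\]
For small $\eps$ the cubes $20I$ have bounded overlap. Those for which $\partial I^*$ meets $B(x,\rho)$ lie in $B(x,C\rho)$. So (P2) yields $H^n(\partial D\cap B(x,\rho))\lesssim\rho^n$.

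Finally, let $Y,Y'\in D$ with $|Y-Y'|\ge c_2\eps\delta(Y)$, so that $\delta(Y)+\delta(Y')\lesssim|Y-Y'|$. If $Y\in I^*$ and $I$ meets $P$, we join $Y$ to a point of $I\cap P$ by a segment. Along this segment, $\delta_D$ is bounded below by a multiple of the distance to $Y$, since $I^*$ is convex. We do the same for $Y'$, and connect the two endpoints by (P3). As $\delta_D\gtrsim\delta$ on $P$, the resulting curve satisfies (i).

By (i) and (ii), every ball $B(x,\rho)$ with $x\in\partial D$ and $\rho\le\diam D$ contains balls of radius $\gtrsim\rho$ both in $D$ and in its complement. Projecting along the line through their centers gives the lower bound in (iii). \qed

\section{Proof of Theorem \ref{t:main}}

The implication (c)$\Rightarrow$(d) is immediate, since $\eps|\log t|\le t^\eps+t^{-\eps}$. We prove the other three implications in the cycle.

\subsection{Step 1: (a) implies (b)}

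By (a), we have $\omega^Z(F_Z)\ge K^{-2}$ and $H^n(F_Z)\le K\delta(Z)^n$ for all $Z\in\Omega$. From $\partial B(Z,M\delta(Z))$, the path returns to $B(Z,K\delta(Z))$ with probability $(K/M)^{n-1}$. So $\Omega$ is $M$-thick for large $M$.

Fix $X$ with $\delta(X)=1$, as we may by scaling, and put $\mu=\omega^X$ and $u=G(X,\cdot)$. By Theorem \ref{t:pole}, it suffices to find $F\subset F_X$ with $\mu(F)\gtrsim1$ on which \eqref{e:density} holds.

Let $\mathcal Z$ be a countable dense subset of $\Omega$. The measure $H^n$ is $\sigma$-finite on $\bigcup_{Z\in\mathcal Z}F_Z$. On this set, let $k$ be the density of the absolutely continuous part of $\mu$, and put $k=0$ elsewhere. Let $b=4C_1+2K+8$, with $C_1$ as in Lemma \ref{l:basic}. For $y\in\pom$ and $m\ge1$, set
\[
\Theta_m(y)=b^{mn}\mu\big(B(y,b^{-m})\big).
\]
Note that $\Theta_1\le b^n$ and $\Theta_{m+1}\le b^n\Theta_m$. We call $m\ge2$ an \emph{ascent} at $y$ if $\Theta_m(y)\ge\Theta_{m-1}(y)>0$.

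We claim that if $m$ is an ascent at $y$, and if $\rho=b^{-m}$ and $\Theta=\Theta_m(y)$, then
\begin{equation}\label{e:ascent}
\mu\big(B(y,b\rho)\big)\lesssim\mu\big(B(y,b\rho)\cap\{C^{-1}\Theta\le k\le C\Theta\}\big).
\end{equation}
Indeed, $\mu(B(y,b\rho))\le b^n\Theta\rho^n$, so $u\lesssim\Theta\rho$ on $B(y,4\rho)$ by \eqref{e:u-mu}. By \eqref{e:mu-u} and continuity, there is $Z\in\mathcal Z\cap B(y,2\rho)$ with $u(Z)\gtrsim\Theta\rho$. Then \eqref{e:holder} forces $\delta(Z)\approx\rho$. By \eqref{e:pole} and (a), we have $k\gtrsim\Theta$ almost everywhere on $F_Z$. This set lies in $B(y,b\rho)$ and has $H^n(F_Z)\approx\rho^n$. Since $\int_{F_Z}k\,dH^n\le b^n\Theta\rho^n$, we also have $k\lesssim\Theta$ on half of $F_Z$. So the right side of \eqref{e:ascent} is $\gtrsim\Theta\rho^n$, and the claim follows.

For $j\in\mathbb Z$, let $V_j$ be the set of $y\in\pom$ that have an ascent $m$ with $b^{nj}\le\Theta_m(y)<b^{n(j+1)}$. By the Besicovitch covering theorem and \eqref{e:ascent},
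\[
\mu(V_j)\lesssim\mu\big(\{C^{-1}b^{nj}\le k\le Cb^{nj}\}\big).
\]
The sets on the right have bounded overlap, so $\sum_j\mu(V_j)\lesssim1$. Hence, for a suitable constant $N$, the points that lie in more than $N$ of the sets $V_j$ have $\mu$ measure at most $K^{-2}/2$.

By (a) and the upper density theorem for Hausdorff measure, $\limsup_m\Theta_m(y)\ge c$ for $H^n$-almost every $y\in F_X$. Let $F$ be the set of such $y$ that lie in at most $N$ of the $V_j$. Then $\mu(F)\ge K^{-2}/2$.

Let $y\in F$ and $m<m'$. Suppose that $\Theta_m(y)<b^{nj}\le\Theta_{m'}(y)$. The first index after $m$ at which the sequence reaches $b^{nj}$ is an ascent, and the value there is less than $b^{n(j+1)}$. So $y\in V_j$. This can happen for at most $N$ values of $j$, and therefore
\[
\Theta_{m'}(y)\le b^{n(N+1)}\Theta_m(y).
\]
Taking $m=1$ bounds the sequence from above, and letting $m'\to\infty$ bounds it from below. This gives \eqref{e:density}, and hence (b).

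\subsection{Step 2: (b) implies (c)}\label{s:converse}

For $Z\in\Omega$, let $D_Z$ be a domain which shows that $Z\in\G(\pom,K)$, and put $\nu_Z=\omega_{D_Z}^Z$. By \eqref{e:ainfty}, $\nu_Z(\Omega)\le1-c_*$ for a constant $c_*>0$. By the strong Markov property,
\begin{equation}\label{e:markov}
\omega^Z(E)=\nu_Z(E)+\int_\Omega\omega^W(E)\,d\nu_Z(W)\qquad\text{for Borel }E\subset\pom .
\end{equation}
In particular $\sup_Z(1-\omega^Z(\pom))$ is at most $1-c_*$ times itself. So every $\omega^Z$ is a probability measure.

\begin{lemma}\label{l:JN}
Let $E\subset\pom$ and $f:\Omega\to[0,\infty]$ be Borel. Suppose that there are $C_0\ge1$ and $\gamma>0$ such that, whenever $f(Z)<\infty$,
\[
\nu_Z(E)\le C_0f(Z)^\gamma,\qquad\nu_Z\big(\{W\in\Omega:f(W)>tf(Z)\}\big)\le C_0t^{-\gamma}\quad(t\ge1).
\]
Then $\omega^Z(E)\le(2C_0/c_*)f(Z)^\beta$ for all $Z\in\Omega$, where $\beta>0$ depends only on $c_*$, $C_0$ and $\gamma$.
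\end{lemma}

\begin{proof}
For small $\beta<\gamma$ we have $\nu_Z(E)\le C_0f(Z)^\beta$ and
\[
\int_\Omega f^\beta\,d\nu_Z\le\Big(1-c_*+\frac{C_0\beta}{\gamma-\beta}\Big)f(Z)^\beta\le\Big(1-\frac{c_*}2\Big)f(Z)^\beta .
\]
For $s>0$, the quantity $A_s=\sup_Z\omega^Z(E)/(f(Z)^\beta+s)$ is finite. By \eqref{e:markov}, $A_s\le C_0+(1-c_*/2)A_s$. So $A_s\le2C_0/c_*$, and we let $s\to0$.
\end{proof}

We apply the lemma twice. First, let $H^n(E)<\infty$, and put
\[
f(Z)=\sup_{\rho\ge\delta(Z)}\rho^{-n}H^n(E\cap B(Z,\rho)).
\]
Write $r=\delta(Z)$. By \eqref{e:ainfty}, $\nu_Z(E)\lesssim f(Z)^\theta$. Suppose that $W\in\partial D_Z\cap\Omega$ and $f(W)>tf(Z)$, where $t\ge(K+1)^n$. Then $H^n(E\cap B(W,\rho))>tf(Z)\rho^n$ for some $\rho<r$. By Vitali's lemma and the regularity of $\partial D_Z$, these points $W$ form a set of $H^n$ measure $\lesssim r^n/t$. Its $\nu_Z$ measure is therefore $\lesssim t^{-\theta}$. The lemma gives
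\begin{equation}\label{e:upper}
\omega^X(E)\lesssim\big(H^n(E)/\delta(X)^n\big)^\beta\qquad\text{for all }X\in\Omega\text{ and Borel }E\subset\pom .
\end{equation}

Second, fix $X\in\Omega$ and $\lambda>0$, and suppose that
\begin{equation}\label{e:thin}
\omega^X(E')\le\lambda H^n(E')\qquad\text{for all Borel }E'\subset E .
\end{equation}
Let $\pi(Z)$ be the probability that the path from $X$ hits the closed ball with center $Z$ and radius $\delta(Z)/(2K)$ before time $\tau_\Omega$. Put $f(Z)=\lambda\,\delta(Z)^n/\pi(Z)$. By the strong Markov property and Harnack's inequality in $D_Z$,
\[
\pi(Z)\,\nu_Z(E)\lesssim\omega^X(E\cap\partial D_Z)\lesssim\lambda\,\delta(Z)^n ,
\]
that is, $\nu_Z(E)\lesssim f(Z)$. In the same way, for $W\in\partial D_Z\cap\Omega$ and $\rho=\delta(W)/(2K)$,
\[
\pi(Z)\,\nu_Z(B(W,\rho))\lesssim\pi(W).
\]
So $f(W)>tf(Z)$ implies $\nu_Z(B(W,\rho))\lesssim t^{-1}(\rho/\delta(Z))^n$. By the Besicovitch covering theorem and the regularity of $\partial D_Z$, these points $W$ form a set of $\nu_Z$ measure $\lesssim1/t$. Since $\pi(X)=1$, the lemma shows, after decreasing $\beta$ if necessary, that
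\begin{equation}\label{e:lower}
\omega^X(E)\lesssim\big(\lambda\,\delta(X)^n\big)^\beta\qquad\text{whenever \eqref{e:thin} holds.}
\end{equation}

Among the Borel subsets of $\pom$ on which $H^n$ is $\sigma$-finite, choose one, say $T$, of maximal $\omega^X$ measure. Then $E=\pom\setminus T$ satisfies \eqref{e:thin} for every $\lambda>0$, so $\omega^X(E)=0$ by \eqref{e:lower}. By \eqref{e:upper} and the Radon--Nikodym theorem on $T$, the measure $\omega^X$ has a Poisson kernel $k^X$.

For $t\ge1$, the set $\{\delta(X)^nk^X>t\}$ has $H^n$ measure at most $\delta(X)^n/t$. The set $\{\delta(X)^nk^X<1/t\}$ satisfies \eqref{e:thin} with $\lambda=t^{-1}\delta(X)^{-n}$. By \eqref{e:upper} and \eqref{e:lower}, both sets have harmonic measure $\lesssim t^{-\beta}$. Hence
\[
\int\big(\delta(X)^nk^X\big)^{p-1}\,d\omega^X\lesssim1\qquad\text{for }|p-1|\le\beta/2,
\]
which is (c).

\subsection{Step 3: (d) implies (a)}

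Let $A\ge1$ bound the supremum in (d). Put $E_Z(t)=\{|\log(\delta(Z)^nk^Z)|\le t\}$. Then $\omega^Z(E_Z(t))\ge1-A/t$ and $H^n(E_Z(t))\le e^t\delta(Z)^n$. Moreover,
\begin{equation}\label{e:ui}
\omega^Z(E)\le A/t+e^t\delta(Z)^{-n}H^n(E)\qquad\text{for Borel }E\subset\pom .
\end{equation}

We first show that $\Omega$ is thick. Let $\delta(X)=1$, put $T=\tau_{B(X,2)}$, and let $h(Y)=\PP^Y(\tau_\Omega\le T)$. This function is non-negative and harmonic in $B(X,1)$. For $0<\rho<1$, let $Y$ be the point with $\delta(Y)=\rho$ on a segment from $X$ to a nearest boundary point. By Harnack's inequality, $h(Y)\le2\rho^{-n}h(X)$.

Let $E=E_Y(2A)$, and define $f(W)=\omega^W(E)$ in $\Omega$ and $f=0$ elsewhere. The law of $\xi_T$ under $\PP^Y$ is at most a dimensional constant $C_n$ times its law under $\PP^X$. Therefore
\[
\tfrac12\le\omega^Y(E)\le h(Y)+C_n\EE^Xf(\xi_T)\le2\rho^{-n}h(X)+C_n\big(h(X)+\omega^X(E)\big).
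\]
By \eqref{e:ui}, $\omega^X(E)\le A/t+e^{t+2A}\rho^n$. We choose $t$ large, and then $\rho$ small, so that $C_n\omega^X(E)\le1/4$. It follows that $h(X)\ge c(n,A)$. By scaling, $\Omega$ is thick.

Now let $X\in\Omega$ be arbitrary. By \eqref{e:decay}, there is a constant $K$ with $\omega^X(B(X,K\delta(X)))\ge3/4$. The set $F_X=E_X(2A)\cap B(X,K\delta(X))$ then has harmonic measure at least $1/4$, and $k^X\approx\delta(X)^{-n}$ on it. So $H^n(F_X)\gtrsim\delta(X)^n$, and (a) holds. This completes the proof of Theorem \ref{t:main}. \qed

\begin{remark}
Theorem \ref{t:pole} also has a converse at a single pole. Suppose that $D$ shows that $X\in\G(\pom,K)$, and put $r=\delta(X)$. By the maximum principle and \eqref{e:ainfty}, $\omega^X\gtrsim r^{-n}H^n$ on a set $F_0\subset\partial D\cap\pom$ with $H^n(F_0)\approx r^n$. By the covering theorems and the regularity of $\partial D$, half of the points $y\in F_0$ satisfy $H^n(F_0\cap B(y,\rho))\gtrsim\rho^n$ and $\omega^X(B(y,\rho))\lesssim(\rho/r)^n$ for all $\rho\le r$. These points form a set $F$ as in Theorem \ref{t:pole}.
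\end{remark}

\end{document}
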